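\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{exa}[equation]{Example}
\newtheorem{question}[equation]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Ho}{\mathrm{H}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathbf{e}}
\renewcommand{\paragraph}[1]{\bigskip \noindent \textbf{#1.}}

\title[Bott Vanishing for H\"older Foliated Bundles]
{The Critical H\"older Exponent in Bott's Vanishing Theorem
for Foliated Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

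\begin{document}

\begin{abstract}
Let $\F$ be a smooth foliation of codimension $q$, and let $E$ be a
vector bundle whose transition functions are constant along the leaves.
If these functions are smooth, then by Bott's theorem the real Chern
ring of $E$ vanishes above degree $2q$. We prove that the theorem holds
for transition functions of H\"older class $C^{\alpha}$ if and only if
$\alpha > q/(q+1)$. At the critical exponent we construct a
transversely affine foliation and a foliated line bundle $L$ with
$c_{1}(L)^{q+1} \neq 0$.

We also obtain: (1) the exact vanishing range, in every codimension, for
$\alpha = \frac12, \frac23, \frac34, \ldots$; (2) a vanishing theorem
for merely continuous line bundles, which is sharp in codimension one;
and (3) the nonexistence of any natural extension of the secondary
class to the critical exponent.
\end{abstract}

\maketitle

\tableofcontents

\setcounter{section}{-1}
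\section{Introduction}

Let $M$ be a manifold, not necessarily compact, with a smooth foliation
$\F$ of codimension $q$. A vector bundle $E$ on $M$ is {\em foliated} if
it is given by transition functions that are locally constant along the
leaves. The basic example is the normal bundle of $\F$. Bott \cite{Bo1}
proved that its real Pontryagin ring vanishes above degree $2q$. The
same holds for the real Chern ring of any smooth foliated bundle (see
\cite{KT}). One glues the trivial connections of the local frames by a
partition of unity, and notes that the curvature lies in the ideal
generated by the conormal bundle. With integer coefficients the
statement is false \cite{BH}.

This argument differentiates the transition functions across the leaves,
whereas the conclusion makes sense as soon as they are continuous. The
problem is to decide how much regularity is really needed.

The earlier work on low regularity concerns normal bundles. Tsuboi
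\cite{Ts1} showed that the classifying space for framed $C^{1}$
foliations is contractible, so in that class there is no vanishing
theorem at all. For H\"older classes see \cite{Ts2}, and for a recent
survey see \cite{Na}. In the other direction, Hurder and Katok \cite{HK}
defined the Godbillon--Vey invariant for codimension one foliations of
class $C^{1+\alpha}$ with $\alpha > \frac12$ (see also \cite{Ts3}).
The exponent $\frac12$ is that of Young's integral \cite{Yo}.
Z\"ust \cite{Zu} showed that in dimension $q$ the integral
$\int f_{0}\, \dd f_{1} \wedge \cdots \wedge \dd f_{q}$ extends to
$C^{\alpha}$ functions for $\alpha > q/(q+1)$. Their oscillating
examples show that the estimates break down at these exponents.

The failure of an estimate does not produce a nonzero characteristic
class. Over a smooth foliation we know of no earlier example of a
foliated bundle that violates Bott's bound, even with continuous
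transition functions. In this paper we construct such examples, with the
highest possible H\"older regularity. Our results are as follows.

\paragraph{The Critical Exponent}
By a Chern class {\em of weight $k$} we mean a homogeneous polynomial in
the Chern classes which lies in $\Ho^{2k}(M; \R)$.

\begin{thm} \label{thm0}
Let $q \geq 1$ and $0 < \alpha \leq 1$. The following are equivalent.
\begin{enumerate}
\item For every smooth foliation of codimension $q$ and every foliated
bundle of class $C^{\alpha}$, all Chern classes of weight greater than
$q$ vanish.
\item $\alpha > q/(q+1)$.
\end{enumerate}
\end{thm}

The implication (2)$\Rightarrow$(1) is a mollification estimate of a
familiar kind: classes of weight $k$ vanish when $k\alpha > q$
(Theorem \ref{thm2}). The substance of the paper is the converse,
Theorem \ref{thm4}. It has two ingredients. The first is a foliated line
bundle on the torus $\T^{2q+1}$ which bounds, for a topological reason,
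with nonzero relative Chern number. The second is an identity in the
homology of a solvable group (Proposition \ref{prop3}). It shows that
the same torus also bounds rationally with a topologically trivial
bundle, once Weierstrass functions are allowed in the holonomy. Together
the two fillings form a cycle on which $c_{1}^{q+1}$ is nonzero.

Lacunary series are the classical test functions for Young's integral.
The use of an infinite self-similar sum to kill a homology class goes
back to Mather \cite{Ma}. There the summands have disjoint supports.
Ours overlap, and the resulting cross terms are removed by a finite
group of translations. No room is lost in this way, which is why the
critical exponent itself is reached.

\paragraph{Higher Weights}
Suppose $\alpha = d/(d+1)$ for an integer $d \geq 1$. Then in every
codimension $q$, the largest weight of a nonzero Chern class of a
$C^{\alpha}$ foliated bundle is exactly $\lfloor q/\alpha \rfloor$
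(Corollary \ref{cor4b}).

\paragraph{Continuous Line Bundles}
The bound $q/\alpha$ tends to infinity as $\alpha \to 0$, and Tsuboi's
theorem might suggest that nothing survives in the limit. However, if
the foliation is smooth then every continuous foliated line bundle
satisfies $c_{1}^{k} = 0$ for $k \geq q(q+5)/2$ (Theorem \ref{thm5}).
This completes the picture for line bundles in codimension one:
$c_{1}^{3}$ always vanishes, and $c_{1}^{2}$ can be nonzero precisely
when $\alpha \leq \frac12$.

\paragraph{Secondary Classes}
A smooth foliated Hermitian line bundle with a trivialization has a
Chern--Simons class of degree $2q+1$. Theorem \ref{thm6} says that it
has no natural extension to bundles of class $C^{\alpha}$ when
$\alpha \leq q/(q+1)$. No continuity is required of the extension.

\medskip
Two limitations should be stated. Our examples are not normal bundles,
so we make no claim about the optimal exponent for the normal bundle of
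a $C^{1+\alpha}$ foliation. Also, we do not determine the largest
nonzero weight for every pair $(q, \alpha)$; see Question \ref{que4}.

\section{Foliated Bundles}

In this section we fix the terminology and describe a source of foliated
manifolds. We write $\T = \R/\Z$ and $\ee(t) = \exp(2\pi\sqrt{-1}\,t)$.
The closed unit disc in $\mathbb{C}$ is $\D$, and $\ee$ identifies $\T$
with $\partial\D$. Homology has rational coefficients. For
$0 < \alpha \leq 1$, ``of class $C^{\alpha}$'' means locally
$\alpha$-H\"older, and ``of class $C^{0}$'' means continuous.

A smooth foliation $\F$ of codimension $q$ on $M$ is given by an open
cover $\{U_{i}\}$ and smooth submersions $p_{i} : U_{i} \to \R^{q}$,
such that $p_{i} = \gamma_{ij} \circ p_{j}$ on $U_{i} \cap U_{j}$ for
local diffeomorphisms $\gamma_{ij}$. It is {\em transversely affine} if
the $\gamma_{ij}$ can be taken affine. A function is {\em basic of class
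$C^{\alpha}$} if locally it has the form $h \circ p_{i}$, with $h$ of
class $C^{\alpha}$.

\begin{dfn}
A {\em $C^{\alpha}$ foliated bundle} is a complex vector bundle together
with an atlas whose transition matrices $g_{ij}$ are basic of class
$C^{\alpha}$.
\end{dfn}

\begin{exa} \label{exa1}
Foliate $\T^{q} \times \T^{q}$, with coordinates $(y, t)$, by the tori
$y = \mathrm{const}$. The identifications
$(y, t, w) \sim (y, t+n, \ee(n \cdot y) w)$, $n \in \Z^{q}$, define a
smooth foliated line bundle. Its Chern class is
$\pm\sum_{a} \dd y_{a} \wedge \dd t_{a}$, so $c_{1}^{q} \neq 0$.
\end{exa}

A real cohomology class vanishes if it integrates to zero over every
smooth cycle. In proving vanishing theorems we may therefore work near a
compact set $N \subset M$. There we use finitely many charts $U_{i}$,
and smooth functions $\rho_{i} \geq 0$ with compact support in $U_{i}$
and $\sum \rho_{i} = 1$ near $N$. After refining the cover we may assume
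that
\begin{equation} \label{eqn1}
g_{ij} = h_{ij} \circ p_{j} \quad \text{on } U_{i} \cap U_{j} .
\end{equation}

Now let $B$ be a finite CW complex, and let $A \to B$ be a {\em flat
affine bundle}, that is, a bundle with fiber $\R^{q}$ and locally
constant affine transition maps. A function on an open set
$A' \subset A$ is called basic if, in flat trivializations, it locally
depends only on the fiber coordinate. Thus we can speak of $C^{\alpha}$
foliated bundles on $A'$. The next lemma is a simple case of Haefliger's
graph construction \cite{Hae}.

\begin{lem} \label{lem1}
Let $L$ be a $C^{\alpha}$ foliated line bundle on $A'$, and let
$\sigma : B \to A'$ be a continuous section. Then there are a manifold
$M$ with a transversely affine foliation of codimension $q$, a
$C^{\alpha}$ foliated line bundle $L_{M}$, and a continuous map
$B \to M$ which pulls $L_{M}$ back to $\sigma^{*}L$.
\end{lem}

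\begin{proof}
There is an open set $U$ in some Euclidean space with a retraction
$r : U \to B$ (\cite{Hat} Corollary A.10). The flat bundle $r^{*}A$ is a
smooth manifold, and its fiber coordinates define a transversely affine
foliation. Let $M \subset r^{*}A$ be the preimage of $A'$, and let
$L_{M}$ be the pullback of $L$. The required map is
$b \mapsto (b, \sigma(b))$.
\end{proof}

\section{Approximate Chern--Weil Theory}

We shall apply Bott's gluing of local trivial connections \cite{Bo2} to
mollified transition functions. These no longer form a cocycle, so it is
convenient to express the gluing by idempotent matrices. Recall that the
image of a smooth idempotent matrix $\Pi$ has the connection
$\Pi \circ \dd$, with curvature $\Pi\, \dd\Pi \wedge \dd\Pi$.

\begin{thm} \label{thm2}
Let $\F$ be a smooth foliation of codimension $q$, and let $E$ be a
$C^{\alpha}$ foliated bundle. If $k\alpha > q$, then all Chern classes
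of $E$ of weight $k$ vanish.
\end{thm}

\begin{proof}
Fix a smooth $2k$-cycle $\zeta$, with support $N$, and use the notation
of (\ref{eqn1}). All estimates below are uniform on $N$ as
$\epsilon \to 0$.

Choose a Riemannian metric on $M$. Let $|\cdot|_{\epsilon}$ be the
metric obtained by multiplying the lengths of vectors orthogonal to $\F$
by $\epsilon^{-1}$. In this metric a fixed differential form has norm
$O(1)$, and $|\dd p_{j}|_{\epsilon} = O(\epsilon)$. Only $q$ directions
are stretched, so the volume of $\zeta$ is $O(\epsilon^{-q})$.

Let $h_{ij}^{\epsilon}$ be the convolution of $h_{ij}$ with a standard
mollifier of radius $\epsilon$, and put
$g_{ij}^{\epsilon} := h_{ij}^{\epsilon} \circ p_{j}$. This is defined
near $\operatorname{supp}\rho_{i} \cap \operatorname{supp}\rho_{j}$.
Since $h_{ij}^{\epsilon} - h_{ij} = O(\epsilon^{\alpha})$ and
$\dd h_{ij}^{\epsilon} = O(\epsilon^{\alpha-1})$, we have
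\begin{equation} \label{eqn2}
g_{ij}^{\epsilon} - g_{ij} = O(\epsilon^{\alpha}), \qquad
|\dd g_{ij}^{\epsilon}|_{\epsilon} = O(\epsilon^{\alpha}) .
\end{equation}

Near $N$ set $\chi_{i} := \rho_{i} / (\sum_{j} \rho_{j}^{2})^{1/2}$, and
form the block matrices
\[ P := (\chi_{i}\chi_{j}\, g_{ij}), \qquad
P_{\epsilon} := (\chi_{i}\chi_{j}\, g_{ij}^{\epsilon}) . \]
By the cocycle condition $P$ is a continuous idempotent, with image
isomorphic to $E$. The map
\[ \Theta(Q) := \frac{1}{2\pi\sqrt{-1}}
\oint_{|z-1| = 1/2} (z - Q)^{-1}\, \dd z \]
is holomorphic near the set of idempotent matrices. Its values are
idempotents, and it fixes every idempotent. So for small $\epsilon$ the
matrix $\Pi_{\epsilon} := \Theta(P_{\epsilon})$ is a smooth idempotent
close to $P$, and its image is isomorphic to $E$ near $N$.

Fix a point $y \in N$. Near $y$ only the indices $i$ with
$y \in \operatorname{supp}\rho_{i}$ contribute. Let $l$ be one of them.
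Freeze the transition matrices at $y$, and define near $y$ the smooth
idempotent
\[ P^{y} := (\chi_{i}\chi_{j}\, g_{ij}(y)) = S S' , \]
where $S$ is the block column $(\chi_{i}\, g_{il}(y))$ and $S'$ is the
block row $(\chi_{j}\, g_{lj}(y))$. We have $S'S = 1$. In the frame $S$
the connection matrix is $S' \dd S = \sum \chi_{i}\, \dd\chi_{i} = 0$.
Hence $P^{y}\, \dd P^{y} \wedge \dd P^{y} = 0$.

By (\ref{eqn2}), the values at $y$ of $P_{\epsilon} - P^{y}$ and
$\dd P_{\epsilon} - \dd P^{y}$ are $O(\epsilon^{\alpha})$ in the norm
$|\cdot|_{\epsilon}$. Since $\Theta(P^{y}) = P^{y}$, the chain rule
gives the same bounds for $\Pi_{\epsilon} - P^{y}$ and
$\dd\Pi_{\epsilon} - \dd P^{y}$. Therefore
\[ |\Pi_{\epsilon}\, \dd\Pi_{\epsilon} \wedge
\dd\Pi_{\epsilon}|_{\epsilon} = O(\epsilon^{\alpha}) . \]
A Chern form of weight $k$ then has norm $O(\epsilon^{k\alpha})$, and
its integral over $\zeta$ is $O(\epsilon^{k\alpha - q})$. This integral
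does not depend on $\epsilon$, so it is zero.
\end{proof}

\section{Weierstrass Functions and Abelian Cycles}

Fix $q \geq 1$. In this section
\[ \alpha := \frac{q}{q+1}, \qquad \lambda := 2^{q+1}, \qquad
a := 2^{-q} . \]
Thus
\begin{equation} \label{eqn3}
a = \lambda^{-\alpha}, \qquad a^{q+1}\lambda^{q} = 1 .
\end{equation}
Let $G$ be the discrete group of transformations of $\R^{q} \times \R$
of the form
\[ (x, w) \mapsto (\lambda^{n}x + b,\ w + h(x)) , \]
where $n \in \Z$, $b \in \R^{q}$, and $h$ is a real function of class
$C^{\alpha}$. It contains the elements
\[ \tau_{b}(x, w) := (x + b, w), \quad
\delta(x, w) := (\lambda x, w), \quad
s_{h}(x, w) := (x, w + h(x)) . \]

Pairwise commuting elements $g_{1}, \ldots, g_{n}$ of $G$ define a
homomorphism $\Z^{n} \to G$. Let
$\langle g_{1}, \ldots, g_{n} \rangle \in \Ho_{n}(G)$ be the image of
the fundamental class of $\T^{n}$. Inside an abelian subgroup this is
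the Pontryagin product of $n$ classes of degree one, so it is additive
in each argument. It is unchanged by simultaneous conjugation of the
$g_{i}$. For these facts see \cite{Br} \S V.5 and \S II.6.

Let $b_{1}, \ldots, b_{q}$ be the standard basis of $\Z^{q}$. For
$\Z^{q}$-periodic functions $h_{0}, \ldots, h_{q}$ of class $C^{\alpha}$
define
\[ [h_{0}, \ldots, h_{q}] :=
\langle \tau_{b_{1}}, \ldots, \tau_{b_{q}},
s_{h_{0}}, \ldots, s_{h_{q}} \rangle \in \Ho_{2q+1}(G) . \]

\begin{lem} \label{lem3a}
\begin{enumerate}
\item $[h_{0}, \ldots, h_{q}]$ is $\Q$-linear in each argument.
\item $[h_{0}(\cdot + b), \ldots, h_{q}(\cdot + b)] =
[h_{0}, \ldots, h_{q}]$ for all $b \in \R^{q}$.
\item $[h_{0}(\lambda\,\cdot), \ldots, h_{q}(\lambda\,\cdot)] =
\lambda^{q}\, [h_{0}, \ldots, h_{q}]$.
\end{enumerate}
\end{lem}

\begin{proof}
1.\ An additive map between $\Q$-vector spaces is $\Q$-linear.

\noindent 2.\ Conjugate by $\tau_{b}$. It commutes with the
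$\tau_{b_{i}}$, and $\tau_{b}^{-1} s_{h} \tau_{b} = s_{h(\cdot + b)}$.

\noindent 3.\ We have $\delta^{-1} s_{h} \delta = s_{h(\lambda\,\cdot)}$
and $\delta^{-1} \tau_{b} \delta = \tau_{b/\lambda}$. Hence
\[ [h_{0}, \ldots, h_{q}] =
\langle \tau_{b_{1}/\lambda}, \ldots, \tau_{b_{q}/\lambda},
s_{h_{0}(\lambda\,\cdot)}, \ldots, s_{h_{q}(\lambda\,\cdot)} \rangle . \]
Replacing each of the first $q$ entries by its $\lambda$-th power
multiplies this class by $\lambda^{q}$.
\end{proof}

Next we choose the functions to which the lemma will be applied. For
$b \in \frac12\Z^{q}$ and $1 \leq i \leq q$ let
$\eta_{i}(b) := (-1)^{2\, b \cdot b_{i}}$, and let
$\eta_{0} := \eta_{1} \cdots \eta_{q}$. For a subset
$J \subset \{0, \ldots, q\}$, the character $\prod_{j \in J} \eta_{j}$
is trivial only if $J$ is empty or the whole set. Let
$I := [-1, 1]^{q+1}$.

\begin{lem} \label{lem3b}
There are smooth functions $f_{0}, \ldots, f_{q} : \T^{q} \to [-1, 1]$
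with the following properties.
\begin{enumerate}
\item $f_{j}(x + b) = \eta_{j}(b) f_{j}(x)$ for $b \in \frac12\Z^{q}$.
\item Some triangulation of $\T^{q}$ is a union of subcomplexes
$C_{0}, \ldots, C_{q}$, such that $f_{j}$ takes only the values $\pm 1$
on a neighborhood of $C_{j}$.
\item The map $f = (f_{0}, \ldots, f_{q}) : \T^{q} \to \partial I$ has
degree $\pm 2^{q-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let
\[ v_{0}(x) := \prod_{i=1}^{q} \cos 2\pi x_{i}, \qquad
v_{i}(x) := \sin 2\pi x_{i} \quad (1 \leq i \leq q) . \]
These functions have property 1, and they have no common zero. Choose
$R$ so large that the open sets $O_{j} := \{R|v_{j}| > 1\}$ cover
$\T^{q}$. Let $\phi : \R \to [-1, 1]$ be smooth and odd, positive on
$(0, \infty)$, and equal to $1$ on $[1, \infty)$. Put
$f_{j} := \phi(R v_{j})$. Then property 1 holds. For property 2, take a
triangulation in which every closed simplex lies in some $O_{j}$, and
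let $C_{j}$ be the union of the closed simplices contained in $O_{j}$.

By property 2, $f$ takes values in $\partial I$. Since
$\sum f_{j} v_{j} > 0$, the maps $f$ and $v = (v_{0}, \ldots, v_{q})$
are homotopic in $\R^{q+1} - \{0\}$. The preimage under $v$ of the
positive $0$-th coordinate axis consists of the $2^{q-1}$ points of
$\{0, \frac12\}^{q}$ at which $v_{0} = 1$. At each of them the Jacobian
of $(v_{1}, \ldots, v_{q})$ equals $(2\pi)^{q} v_{0} > 0$. So they all
contribute to the degree with the same sign.
\end{proof}

\begin{prop} \label{prop3}
$[f_{0}, \ldots, f_{q}] = 0$ in $\Ho_{2q+1}(G)$.
\end{prop}

\begin{proof}
Define the Weierstrass functions
\[ W_{j}(x) := \sum_{n \geq 0} a^{n} f_{j}(\lambda^{n} x), \qquad
W'_{j}(x) := a\, W_{j}(\lambda x) , \]
so that $W_{j} = f_{j} + W'_{j}$. They are $\Z^{q}$-periodic. Since
$a = \lambda^{-\alpha}$ and $0 < \alpha < 1$,
\[ |W_{j}(x) - W_{j}(x')| \leq
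C \sum_{n \geq 0} \lambda^{-n\alpha} \min(1, \lambda^{n} |x - x'|)
\leq C' |x - x'|^{\alpha} . \]
So they are of class $C^{\alpha}$.

Expand $[W_{0}, \ldots, W_{q}]$ by multilinearity. There is one term
$\theta_{J}$ for each $J \subset \{0, \ldots, q\}$, with entries $f_{j}$
for $j \in J$ and $W'_{j}$ for $j \notin J$. As $\lambda$ is even, each
$W'_{j}$ is invariant under $\frac12\Z^{q}$. Lemma \ref{lem3a}(2) gives
\[ \theta_{J} = \Bigl( \prod_{j \in J} \eta_{j}(b) \Bigr) \theta_{J}
\qquad \text{for all } b \in \tfrac12\Z^{q} . \]
Hence $\theta_{J} = 0$ unless $J$ is empty or the whole set, and
\[ [W_{0}, \ldots, W_{q}] =
[f_{0}, \ldots, f_{q}] + [W'_{0}, \ldots, W'_{q}] . \]
Finally, by parts 1 and 3 of Lemma \ref{lem3a} and by (\ref{eqn3}),
\[ [W'_{0}, \ldots, W'_{q}] =
a^{q+1}\lambda^{q}\, [W_{0}, \ldots, W_{q}] =
[W_{0}, \ldots, W_{q}] . \qedhere \]
\end{proof}

\section{The Critical Line Bundle}

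Here is our main result. Together with Theorem \ref{thm2} it proves
Theorem \ref{thm0}.

\begin{thm} \label{thm4}
For every $q \geq 1$ there are a manifold $M$ with a transversely affine
foliation of codimension $q$, and a foliated line bundle $L$ of class
$C^{q/(q+1)}$, such that
\[ c_{1}(L)^{q+1} \neq 0 \quad \text{in } \Ho^{2q+2}(M; \Q) . \]
\end{thm}

We first build the two fillings mentioned in the Introduction. The
notation is that of Section 3.

A principal $G$-bundle over a finite complex $B$ determines a flat
affine bundle $A_{B} \to B$, through the action on $x$. The action on
$w$ gives a bundle of $\R$-torsors over $A_{B}$. Applying $\ee$ we get a
$C^{\alpha}$ foliated line bundle $L_{B}$ on $A_{B}$. Every continuous
section of the $\R$-torsor gives a unit section of $L_{B}$.

Let $X := \T^{q} \times \T^{q+1}$, with coordinates $(y, t)$. Give it
the $G$-bundle with holonomy
$\tau_{b_{1}}, \ldots, \tau_{b_{q}}, s_{f_{0}}, \ldots, s_{f_{q}}$.
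The associated bundles are described by the identifications
\begin{equation} \label{eqn4}
(y, t, x, w) \sim (y + m,\ t + n,\ x + m,\ w + n \cdot f(x)),
\qquad m \in \Z^{q},\ n \in \Z^{q+1} .
\end{equation}
Thus $A_{X}$ is pulled back from $\T^{q}$ and has the section $x = y$.
The $\R$-torsor has the section $w = t \cdot f(x)$.

By Proposition \ref{prop3} the classifying map $X \to BG$ kills the
fundamental class. Hence, up to homotopy, it factors through a cellular
map $X \to V_{0}$ to a finite subcomplex of $BG$ in which the
fundamental class is already zero. Let $V$ be the mapping cylinder of
$X \to V_{0}$. Then $X \subset V$, the $G$-bundle extends over $V$, and
\begin{equation} \label{eqn4b}
[X] = 0 \quad \text{in } \Ho_{2q+1}(V) .
\end{equation}
This is the first filling.

For the second one, we fill in the $j$-th circle of $\T^{q+1}$ over the
set where its holonomy $\ee(f_{j})$ is trivial. In general, let $Y$ be a
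finite complex of dimension $q$ which is a union of subcomplexes
$Y_{0}, \ldots, Y_{q}$. Define
\[ Z(Y) := \{ (y, z) \in Y \times \D^{q+1} \mid
|z_{j}| = 1 \text{ whenever } y \notin Y_{j} \} . \]
This is a finite complex containing $Y \times \T^{q+1}$.

\begin{lem} \label{lem4a}
$\Ho_{n}(Z(Y)) = 0$ for $n > 2q$.
\end{lem}

\begin{proof}
Filter $Z(Y)$ by the preimages of the skeleta of $Y$. Over an open cell
the fiber $\Phi$ is constant. It is a product of circles and discs, with
at least one disc, because the $Y_{j}$ cover $Y$. So $\Phi$ has no
homology above degree $q$. The relative homology in degree $n$ of the
$i$-th step of the filtration is the sum of the groups
$\Ho_{n-i}(\Phi)$ over the $i$-cells, and $i \leq q$.
\end{proof}

Let $Z := Z(\T^{q})$, formed with the subcomplexes $C_{j}$ of Lemma
\ref{lem3b}. Then $X \subset Z$. Let $A_{Z}$ be the pullback to $Z$ of
the flat affine bundle on $\T^{q}$ used in (\ref{eqn4}). Choose $r > 0$
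such that, for each $j$, $f_{j}$ takes only the values $\pm 1$ on the
$r$-neighborhood of $C_{j}$. Put
\[ A'_{Z} := \{ |x - y| < r \} \subset A_{Z} . \]

On the open set $\{z_{j} \neq 0\}$ of $A'_{Z}$ write
$z_{j} = |z_{j}|\, \ee(t_{j})$, and define a line bundle $L_{j}$ by the
identification
\begin{equation} \label{eqn4c}
(t_{j}, \nu) \sim (t_{j} + 1,\ \ee(f_{j}(x))\, \nu),
\qquad \nu \in \mathbb{C} .
\end{equation}
On the open set $\{|z_{j}| < 1\}$ we have $y \in C_{j}$, and hence
$\ee(f_{j}(x)) = 1$. So $\nu$ is a single-valued coordinate on
$\{0 < |z_{j}| < 1\}$, and we use it to extend $L_{j}$ across
$z_{j} = 0$. Then
\[ L_{Z} := L_{0} \otimes \cdots \otimes L_{q} \]
is a foliated line bundle on $A'_{Z}$, which agrees with $L_{X}$ over
$X$.

Pull $L_{Z}$ back to $Z$ by the section $x = y$. Over $X$ this bundle
has the unit section $\ee(t \cdot f(y))$. We obtain a relative Chern
class $\bar{c} \in \Ho^{2}(Z, X; \Q)$.

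\begin{lem} \label{lem4b}
There is a class $\xi \in \Ho_{2q+2}(Z, X)$ with $\partial\xi = [X]$ and
\[ \langle \bar{c}^{\,q+1}, \xi \rangle = \pm 4^{q} (q+1)!\, . \]
\end{lem}

\begin{proof}
By Lemma \ref{lem4a} the boundary map
$\Ho_{2q+2}(Z, X) \to \Ho_{2q+1}(X)$ is bijective. This defines $\xi$.
We evaluate $\bar{c}^{\,q+1}$ by comparing with a product of spheres.

Consider the $2$-sphere
\[ \Sigma := \partial([-1, 1] \times \D) =
\{ (u, z) \mid |z| = 1 \text{ or } u = \pm 1 \} . \]
The recipe (\ref{eqn4c}), with $u$ in place of $f_{j}(x)$, defines a
line bundle $\ell$ on $\Sigma$. It has the unit section $\ee(tu)$ over
the cylinder $|z| = 1$. In the trivializations over the two caps
$u = \pm 1$, this section has boundary values $z^{\pm 1}$. The
coordinate $z$ induces opposite orientations of $\Sigma$ on the two
caps. Therefore $\ell$ has degree $\pm 2$.

Let $S := \Sigma^{q+1}$, with the line bundle
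$\ell \boxtimes \cdots \boxtimes \ell$. Its Chern class $c$ satisfies
\begin{equation} \label{eqn4d}
\langle c^{q+1}, [S] \rangle = \pm 2^{q+1} (q+1)!\, .
\end{equation}
Over the product of cylinders $S_{0} := I \times \T^{q+1}$ the bundle
has the section $\ee(t \cdot u)$, which lifts $c$ to a class
$\bar{c}_{0} \in \Ho^{2}(S, S_{0}; \Q)$.

Put $Z_{0} := Z(\partial I)$, formed with the subcomplexes
$\{u_{j} = \pm 1\}$. Then $S = S_{0} \cup Z_{0}$, and
\[ X_{0} := S_{0} \cap Z_{0} = \partial I \times \T^{q+1} \]
is the boundary of $S_{0}$. By excision, $[S]$ determines a class
$\xi_{0} \in \Ho_{2q+2}(Z_{0}, X_{0})$, and
$\partial\xi_{0} = \pm[X_{0}]$.

The formula $F(y, z) := (f(y), z)$ defines a map
$F : (Z, X) \to (Z_{0}, X_{0})$. It is compatible with the line bundles
and their sections, so $F^{*}\bar{c}_{0} = \bar{c}$. By Lemma
\ref{lem3b}(3), $F_{*}[X] = \pm 2^{q-1}[X_{0}]$. By Lemma \ref{lem4a}
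the boundary map is injective on $\Ho_{2q+2}(Z_{0}, X_{0})$, so
$F_{*}\xi = \pm 2^{q-1}\xi_{0}$. Now use (\ref{eqn4d}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
Let $B := Z \cup_{X} V$. The bundles $A_{Z}$ and $A_{V}$ glue to a flat
affine bundle $A \to B$. Let $A' \subset A$ be the complement of the
closed set $A_{Z} - A'_{Z}$. The line bundles $L_{Z}$ and $L_{V}$ glue
to a line bundle $L$ on $A'$.

This bundle is $C^{\alpha}$ foliated along the seam too. Indeed, the set
where all $z_{j} \neq 0$, together with a collar of $X$ in the mapping
cylinder, is a neighborhood of $X$ in $B$. It retracts onto $X$, and
over it all our data are pulled back from $X$.

The section $x = y$ over $Z$ extends to a section $\sigma : B \to A'$,
since the fibers of $A_{V}$ are contractible. For the same reason the
section $t \cdot f(y)$ of the $\R$-torsor extends from $\sigma(X)$ to
$\sigma(V)$. Hence the unit section $\ee(t \cdot f(y))$ of
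$\sigma^{*}L$ extends from $X$ to $V$. It follows that
$c_{1}(\sigma^{*}L)$ is the image of
\[ \bar{c} \in \Ho^{2}(Z, X; \Q) \cong \Ho^{2}(B, V; \Q) . \]

Regard $\xi$ as an element of $\Ho_{2q+2}(B, V)$. By (\ref{eqn4b}) its
boundary in $\Ho_{2q+1}(V)$ is zero. So it lifts to a class
$\zeta \in \Ho_{2q+2}(B)$, and by Lemma \ref{lem4b}
\[ \langle c_{1}(\sigma^{*}L)^{q+1}, \zeta \rangle =
\langle \bar{c}^{\,q+1}, \xi \rangle \neq 0 . \]
Lemma \ref{lem1} now provides the manifold $M$.
\end{proof}

\begin{cor} \label{cor4a}
Let $1 \leq m \leq q$ and $d := \lfloor q/m \rfloor$. There are a
transversely affine foliation of codimension $q$ and a foliated line
bundle of class $C^{d/(d+1)}$ with $c_{1}^{q+m} \neq 0$.
\end{cor}

\begin{proof}
Write $q = d_{1} + \cdots + d_{m}$ with all $d_{i} \geq d$. Let
$(M_{i}, L_{i})$ be given by the theorem in codimension $d_{i}$, and let
$\zeta_{i}$ be a cycle of dimension $2d_{i} + 2$ on which
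$c_{1}(L_{i})^{d_{i}+1}$ is nonzero. Take the product foliation on
$\prod M_{i}$ and $L := L_{1} \boxtimes \cdots \boxtimes L_{m}$. The
value of $c_{1}(L)^{q+m}$ on $\zeta_{1} \times \cdots \times \zeta_{m}$
is a multinomial coefficient times
$\prod_{i} \langle c_{1}(L_{i})^{d_{i}+1}, \zeta_{i} \rangle$.
\end{proof}

\begin{cor} \label{cor4b}
Let $\alpha = d/(d+1)$ for an integer $d \geq 1$, and let $q \geq 1$.
Among all $C^{\alpha}$ foliated bundles over smooth foliations of
codimension $q$, the largest weight of a nonzero Chern class is
$\lfloor q/\alpha \rfloor$. It is attained by a line bundle.
\end{cor}

\begin{proof}
We have $\lfloor q/\alpha \rfloor = q + m$ with
$m := \lfloor q/d \rfloor$. Theorem \ref{thm2} gives the upper bound. If
$m = 0$ it is attained by Example \ref{exa1}. If $m \geq 1$ then
$\lfloor q/m \rfloor \geq d$, and it is attained by Corollary
\ref{cor4a}.
\end{proof}

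\begin{question} \label{que4}
Is the weight $\lfloor q/\alpha \rfloor$ attained for all
$\alpha \geq \frac12$? The first case we cannot decide is that of weight
$5$ in codimension $3$, for $\frac12 < \alpha \leq \frac35$.
\end{question}

\section{Continuous Line Bundles}

For line bundles the mollification can be made almost independent of the
chart. The price is a dependence on a transverse metric, whose
$q(q+1)/2$ entries behave like additional transverse coordinates. The
device of adjoining the transverse metrics is due to Connes \cite{Co}.

\begin{thm} \label{thm5}
Let $\F$ be a smooth foliation of codimension $q$, and let $L$ be a
$C^{0}$ foliated line bundle. Then $c_{1}(L)^{k} = 0$ in
$\Ho^{2k}(M; \R)$ for $k \geq q(q+5)/2$.
\end{thm}

\begin{proof}
We work near a compact set $N$, as in Section 1. Dividing the $g_{ij}$
by their absolute values and refining the cover, we may assume that
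$g_{ij} = \ee(\phi_{ij})$ with $\phi_{ij}$ real, continuous and basic.
The coboundary of $(\phi_{ij})$ is then locally constant and integral.
Choose relatively compact open sets $U'_{i} \Subset U_{i}$ containing
$\operatorname{supp}\rho_{i}$.

Fix a smooth metric on the normal bundle of $\F$. In the chart $p_{l}$
it is given by a positive definite matrix $Q_{l}(y)$. Let
$\kappa \geq 0$ be a smooth function of compact support with
$\int_{\R^{q}} \kappa(|v|^{2})\, \dd v = 1$. For $y \in U'_{l}$ consider
the probability measure
\[ \mu_{l}(y) := \epsilon^{-q}\,
\kappa\bigl( \epsilon^{-2} |x - p_{l}(y)|^{2}_{Q_{l}(y)} \bigr)
\sqrt{\det Q_{l}(y)}\ \dd x . \]
Suppose $\phi$ is one of the $\phi_{ij}$ and
$y \in U'_{i} \cap U'_{j} \cap U'_{l}$. Near $y$ regard $\phi$ as a
function of $p_{l}$, and put
$\phi^{l}(y) := \int \phi\, \dd\mu_{l}(y)$. By compactness this is
defined for all such $y$ once $\epsilon$ is small. By uniform
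continuity, the functions $\phi$ differ from $\phi(y)$ on the supports
of these measures by at most $\omega = \omega(\epsilon)$, where
$\omega \to 0$ as $\epsilon \to 0$.

The change of chart from $p_{l}$ to $p_{l'}$ is smooth, and its
derivative at $p_{l}(y)$ carries $Q_{l}(y)$ to $Q_{l'}(y)$. By Taylor's
formula it carries $\mu_{l}(y)$ to a measure which differs from
$\mu_{l'}(y)$ by $O(\epsilon)$ in total variation. Both have mass one,
so we may subtract the constant $\phi(y)$ before integrating. This gives
\begin{equation} \label{eqn5a}
\phi^{l} - \phi^{l'} = O(\epsilon\omega) .
\end{equation}
The derivatives of the density of $\mu_{l}$ with respect to $p_{l}$ and
$Q_{l}$ have integral zero. Their $L^{1}$ norms are $O(\epsilon^{-1})$
and $O(1)$ respectively. Hence
\begin{equation} \label{eqn5b}
\dd\phi^{l} = \sum_{a} O(\omega/\epsilon)\, \dd p^{a} +
\sum_{a \leq b} O(\omega)\, \dd Q^{ab} .
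\end{equation}
Here $p^{a}$ and $Q^{ab}$ may be taken to be the components of
$p_{l'}$ and $Q_{l'}$, for any one index $l'$ with $y \in U'_{l'}$.
This is because $p_{l}$ is a smooth function of $p_{l'}$, and $Q_{l}$ is
a smooth function of $p_{l'}$ and $Q_{l'}$.

Put $\psi_{ij} := \sum_{l} \rho_{l}\, \phi_{ij}^{l}$ on
$U'_{i} \cap U'_{j}$. Averaging is linear and preserves constants, so
$(\psi_{ij})$ has the same coboundary as $(\phi_{ij})$. Thus the smooth
cocycle $\ee(\psi_{ij})$ defines a line bundle with the same Chern class
as $L$. Up to sign this class is represented by the form
\[ \Omega = \sum_{j} \dd\rho_{j} \wedge \dd\psi_{ij}
\quad \text{on } U'_{i} . \]
Since $\sum \dd\rho_{l} = 0$, we have
\[ \dd\psi_{ij} =
\sum_{l} (\phi_{ij}^{l} - \phi_{ij}^{l'})\, \dd\rho_{l} +
\sum_{l} \rho_{l}\, \dd\phi_{ij}^{l} . \]
So by (\ref{eqn5a}) and (\ref{eqn5b}), in a fixed Riemannian metric,
\[ \Omega = O(\epsilon\omega) +
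\sum_{a} O(\omega/\epsilon) \wedge \dd p^{a} +
\sum_{a \leq b} O(\omega) \wedge \dd Q^{ab} . \]
A nonzero term of $\Omega^{k}$ contains $n \leq q$ factors of the second
kind and $n' \leq q(q+1)/2$ factors of the third kind. Its size is
$O(\omega^{k} \epsilon^{k - 2n - n'})$. If $k \geq q(q+5)/2$ this is
$O(\omega^{k})$. So the periods of $c_{1}(L)^{k}$ on $N$ tend to zero
with $\epsilon$, and hence they vanish.
\end{proof}

\begin{cor}
Let $0 \leq \alpha \leq 1$. Every $C^{\alpha}$ foliated line bundle over
a smooth foliation of codimension one has $c_{1}^{3} = 0$ in real
cohomology. There is such a bundle with $c_{1}^{2} \neq 0$ if and only
if $\alpha \leq \frac12$.
\end{cor}

\begin{proof}
Take $q = 1$ in Theorems \ref{thm2}, \ref{thm4} and \ref{thm5}.
\end{proof}

\section{Secondary Classes}

Let $\F$ have codimension $q$, and let $L$ be a foliated line bundle
with smooth transition functions of absolute value $1$. Suppose $s$ is a
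smooth unit section. Choose a unitary connection $\nabla$ for which the
frames of the atlas are parallel along the leaves, and write
$\nabla s = 2\pi\sqrt{-1}\, \theta \otimes s$. By Bott's argument
$(\dd\theta)^{q+1} = 0$. So there is a class
\[ \mathrm{cs}(L, s) := [\theta \wedge (\dd\theta)^{q}]
\in \Ho^{2q+1}(M; \R) . \]
It is independent of $\nabla$ and depends only on the homotopy class of
$s$. It is natural for smooth maps transverse to the foliation (cf.\
\cite{KT}).

\begin{thm} \label{thm6}
Let $\alpha \leq q/(q+1)$. The class $\mathrm{cs}$ has no extension to
$C^{\alpha}$ foliated Hermitian line bundles, equipped with a homotopy
class of unit sections, which is natural for smooth transverse maps.
\end{thm}

\begin{proof}
We use the notation of Section 4. Foliate $X$ by the tori
$y = \mathrm{const}$. The section $x = y$ of $A_{X}$ is transverse to
the foliation of $A_{X}$ and induces this foliation on $X$. The pullback
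$L$ of $L_{X}$ is a smooth foliated line bundle, with the unit section
$s = \ee(t \cdot f(y))$. We may take
$\theta = \sum_{j} f_{j}(y)\, \dd t_{j}$. Then
\[ \int_{X} \theta \wedge (\dd\theta)^{q} =
\pm (q+1)! \int_{\T^{q}} f_{0}\, \dd f_{1} \wedge \cdots \wedge
\dd f_{q} . \]
The integral on the right is the degree of $f$ times the volume of $I$.
So $\langle \mathrm{cs}(L, s), [X] \rangle = \pm 4^{q}(q+1)!$, in
agreement with Lemma \ref{lem4b}.

As in Lemma \ref{lem1}, extend the $G$-bundle from $V$ to an open subset
$U \supset V$ of a Euclidean space. Then $A_{U}$ is a foliated manifold.
The bundle $L_{U}$ is of class $C^{q/(q+1)}$, and sections of the
$\R$-torsor give it a well-defined homotopy class of unit sections.
Choose a smooth map $X \to U$ homotopic to the inclusion. It is covered
by a map of flat bundles $A_{X} \to A_{U}$. The composition
$X \to A_{X} \to A_{U}$ is transverse to the foliation, and it pulls
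these data back to $(L, s)$. By (\ref{eqn4b}) it sends $[X]$ to zero in
$\Ho_{2q+1}(A_{U}) \cong \Ho_{2q+1}(U)$. A natural extension of
$\mathrm{cs}$ would therefore vanish on $[X]$, which is a contradiction.
\end{proof}

\begin{thebibliography}{Hae}

\bibitem[Bo1]{Bo1} R.\ Bott, On a topological obstruction to
integrability, in: Global Analysis, Proc.\ Sympos.\ Pure Math.\
\textbf{16}, AMS, 1970, 127--131.

\bibitem[Bo2]{Bo2} R.\ Bott, Lectures on characteristic classes and
foliations, in: Lecture Notes in Math.\ \textbf{279}, Springer, 1972,
1--94.

\bibitem[BH]{BH} R.\ Bott and J.\ Heitsch, A remark on the integral
cohomology of $B\Gamma_{q}$, Topology \textbf{11} (1972), 141--146.

\bibitem[Br]{Br} K.S.\ Brown, Cohomology of Groups, Graduate Texts in
Math.\ \textbf{87}, Springer, 1982.

\bibitem[Co]{Co} A.\ Connes, Cyclic cohomology and the transverse
fundamental class of a foliation, in: Geometric Methods in Operator
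Algebras, Pitman Res.\ Notes Math.\ \textbf{123}, 1986, 52--144.

\bibitem[Hae]{Hae} A.\ Haefliger, Homotopy and integrability, in:
Lecture Notes in Math.\ \textbf{197}, Springer, 1971, 133--163.

\bibitem[Hat]{Hat} A.\ Hatcher, Algebraic Topology, Cambridge Univ.\
Press, 2002.

\bibitem[HK]{HK} S.\ Hurder and A.\ Katok, Differentiability, rigidity
and Godbillon--Vey classes for Anosov flows, Publ.\ Math.\ IH\'ES
\textbf{72} (1990), 5--61.

\bibitem[KT]{KT} F.W.\ Kamber and Ph.\ Tondeur, Foliated Bundles and
Characteristic Classes, Lecture Notes in Math.\ \textbf{493}, Springer,
1975.

\bibitem[Ma]{Ma} J.N.\ Mather, The vanishing of the homology of certain
groups of homeomorphisms, Topology \textbf{10} (1971), 297--298.

\bibitem[Na]{Na} S.\ Nariman, Foliations and diffeomorphism groups,
arXiv:2401.04047.

\bibitem[Ts1]{Ts1} T.\ Tsuboi, On the foliated products of class
$C^{1}$, Ann.\ of Math.\ \textbf{130} (1989), 227--271.

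\bibitem[Ts2]{Ts2} T.\ Tsuboi, On the connectivity of the classifying
spaces for foliations, in: Algebraic Topology, Contemp.\ Math.\
\textbf{96}, AMS, 1989, 319--331.

\bibitem[Ts3]{Ts3} T.\ Tsuboi, Area functionals and Godbillon--Vey
cocycles, Ann.\ Inst.\ Fourier \textbf{42} (1992), 421--447.

\bibitem[Yo]{Yo} L.C.\ Young, An inequality of the H\"older type,
connected with Stieltjes integration, Acta Math.\ \textbf{67} (1936),
251--282.

\bibitem[Zu]{Zu} R.\ Z\"ust, Integration of H\"older forms and currents
in snowflake spaces, Calc.\ Var.\ Partial Differential Equations
\textbf{40} (2011), 99--124.

\end{thebibliography}

\end{document}
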